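\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate,a4wide}
\numberwithin{equation}{section}
\newcommand\RR{{\mathbb R}}
\newcommand\TT{{\mathbb T}}
\newcommand\ZZ{{\mathbb Z}}
\newcommand\eps{\varepsilon}
\newcommand\oo{{\mathfrak o}}
\newcommand{\mc}[1]{{\mathcal #1}}
\DeclareMathOperator*{\osc}{osc}
\newtheorem{proposition}{Proposition}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{definition}{Definition}

\title[Euler equations beyond shocks]{Euler equations beyond shocks for a
Hamiltonian chain with conservative noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We study the Bernardin--Stoltz chain with exponential interactions on a ring of
$n$ sites. The noise exchanges neighboring sites and conserves energy and
volume, and the Hamiltonian part has intensity $n^{-\kappa}$. For
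$1/5<\kappa<1$ we prove that both conserved quantities converge to the entropy
solution of the Euler equations. The result holds for all times, for large and
discontinuous profiles, and from deterministic initial configurations. We also
obtain a rate of convergence, the density profile inside the shock layers for
$\kappa>1/3$, and the non-equilibrium fluctuations beyond shocks for
$1/4<\kappa<1/2$.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A basic problem of statistical mechanics is to derive the Euler equations from a
Hamiltonian dynamics, possibly perturbed by a noise which respects its
conservation laws. Solutions of these equations develop shocks. After that time
weak solutions are not unique, and the microscopic dynamics has to select the one
which produces entropy. Three groups of results are relevant here:
\begin{itemize}
\item The relative entropy method gives the Euler equations for Hamiltonian
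systems with conservative noise \cite{OVY,BEO,BS}, as long as the solution is
smooth.
\item For attractive particle systems with one conservation law, coupling gives
the entropy solution for all times \cite{R91}.
\item Stochastic compensated compactness goes beyond shocks for a two-component
lattice gas \cite{FT} and for isothermal chains \cite{F,MO}. It requires the
noise to be faster than the transport by a factor much larger than $\sqrt n$. It
shows that limit points are weak solutions, but it does not identify a unique
limit.
\end{itemize}
To our knowledge, no hydrodynamic limit beyond shocks is available for a
Hamiltonian dynamics with a noise that conserves the energy.

We prove such a limit for the chain of Bernardin and Stoltz \cite{BS} with the
exponential potential \cite{BG}. We use the scaling of Ahmed, Bernardin,
Gon\c calves and Simon \cite{ABGS}, in which the noise is faster than the
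Hamiltonian flow by a factor of order $n^{\kappa}$. For $\kappa<1$ those authors
showed that equilibrium fluctuations follow a linear transport equation in the
time scale $n^{1+\kappa}$. We show that for $1/5<\kappa<1$ the full nonlinear
Euler system holds in this time scale, arbitrarily far from equilibrium and for
all times. Out of equilibrium, the harmonic version of the chain was treated in
\cite{GHM} for $\kappa\ge1$, where the limit is parabolic. Integrable lattices
without noise have a different hydrodynamics; see \cite{AN} for the Toda lattice.

For the exponential potential, one combination of energy and volume solves a
closed Burgers equation, and we rely on this. The microscopic dynamics is however
not attractive. Its noise conserves every sum $\sum_x g(\eta_x)$, so it does not
drive the system to a Gibbs state by itself. Moreover the energy current is
quadratic in a variable with only exponential tails, so it is not controlled by
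the entropy.

Our proof does not use the relative entropy or any invariant measure. It has three
ingredients.
\begin{itemize}
\item The chain has an approximate microscopic Cole--Hopf transform, which is
accurate as long as no site carries a large energy.
\item The volume cannot concentrate in the wake of the shocks. This follows from
a multiscale estimate for an approximate viscous Burgers equation.
\item The value carried by a tagged oscillator, corrected by the height function,
is an exact submartingale. This leads to a closed kinetic equation for the local
empirical measure, and a maximum principle for that equation excludes large
energies.
\end{itemize}
The microscopic Cole--Hopf transform was found by G\"artner \cite{Ga} for the
exclusion process, where it is exact; see also \cite{BerG,Lab}. Dembo and Tsai
\cite{DT} introduced an approximate one for non-simple exclusion. Our use of
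semiconvexity is a discrete form of Oleinik's estimate, and the maximum principle
is in the spirit of the invariant regions of \cite{CCS}.

\subsection*{Outline of the paper}
Sections \ref{sec:model} and \ref{sec:pde} describe the dynamics and the limiting
equations. The results are stated in Section \ref{sec:res}. In Section
\ref{sec:sketch} we deduce them from three propositions, which are proved in
Sections \ref{sec:CH}, \ref{sec:vol} and \ref{sec:en}.

\subsection*{Notations}
We write $\TT=\RR/\ZZ$ and $\TT_n=\ZZ/n\ZZ$. Functions on $\TT_n$ are seen as
periodic functions on $\ZZ$. We set $\nabla f_x=f_x-f_{x-1}$,
$\Delta f_x=f_{x+1}+f_{x-1}-2f_x$ and $P_t=e^{t\Delta}$, and $p_t$ is the kernel
of $P_t$ on $\ZZ$. The positive constants $C,c$ do not depend on $n$ and may
change from line to line, and $n$ is always large. The symbol $\oo$ denotes a
quantity bounded by $n^{-c}$, uniformly in the variables under consideration. An
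event holds \emph{with overwhelming probability} (w.o.p.) if its complement has
probability $O(n^{-m})$ for every $m$. Integer parts of large lengths and times
are omitted.

\section{The model}\label{sec:model}

Let $V(u)=e^{-u}-1+u$ and $\eps=\alpha n^{-\kappa}$, with $\alpha>0$ and
$0<\kappa<1$. The process $\eta(t)\in\RR^{\TT_n}$ has generator
$\mc L=\eps\mc A+\mc S$, where
\[
\mc Af=\sum_{x\in\TT_n}\big(V'(\eta_{x+1})-V'(\eta_{x-1})\big)\partial_{\eta_x}f,
\qquad
\mc Sf=\sum_{x\in\TT_n}\big(f(\eta^{x,x+1})-f(\eta)\big),
\]
and $\eta^{x,x+1}$ is $\eta$ with the values at $x$ and $x+1$ swapped. This is
the model of \cite{ABGS} with $b=\gamma=1$. Other values of $b$ and $\gamma$, and
negative $\alpha$, reduce to this case by scaling and reflection.

Put $\xi_x=e^{-\eta_x}$. Between exchanges,
\begin{equation}\label{eq:ode}
\dot\eta_x=\eps(\xi_{x-1}-\xi_{x+1}),\qquad
\dot\xi_x=\eps\,\xi_x(\xi_{x+1}-\xi_{x-1}).
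\end{equation}
The volume $\sum\eta_x$ and the energy $\sum V(\eta_x)$ are conserved. So is
$\sum\xi_x$, because $\xi_x=1+V(\eta_x)-\eta_x$.

The \emph{height function} $(h_x(t))_{x\in\ZZ}$ is defined by $h_0(0)=0$,
$\nabla h_x=\xi_x$, and the following rules. Between exchanges
$\dot h_x=\eps\xi_x\xi_{x+1}$, and an exchange on the bond $(x,x+1)$ adds
$\xi_{x+1}-\xi_x$ to $h_x$. The rescaled height is
\[
H^n(t,u)=n^{-1}h_{nu}(tn/\eps),
\]
interpolated linearly in $u$. Finally, let $\ell=\eps^{-1/4}$ and define the
\emph{local empirical measure}
\[
\nu_{t,x}(\varphi)=\frac1{2\ell}\sum_{0<|j|\le\ell}\varphi\big(\eta_{x+j}(t)\big).
\]
We write $\nu_{t,x}(\eta)$ and $\nu_{t,x}(\xi^q)$ when $\varphi(\eta)$ is $\eta$
and $e^{-q\eta}$ respectively.

\section{The Euler equations}\label{sec:pde}

The Euler equations for the energy $e$ and the volume $v$ are \cite{BS,ABGS}
\begin{equation}\label{eq:euler}
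\partial_te=\partial_u\big((e-v)^2\big),\qquad
\partial_tv=-2\,\partial_u(e-v).
\end{equation}
In terms of $\rho=1+e-v$ they read $\partial_t\rho=\partial_u(\rho^2)$ and
$\partial_tv=-2\partial_u\rho$. The characteristic speeds are $-2\rho$ and $0$.

\begin{definition}\label{def:ent}
Let $e_0,v_0\in L^\infty(\TT)$ and $\rho_0=1+e_0-v_0$. The \emph{entropy
solution} of \eqref{eq:euler} is the solution in the sense of distributions for
which $\rho$ is the Kruzhkov solution of $\partial_t\rho=\partial_u(\rho^2)$ with
initial value $\rho_0$, and $v(t)=v_0-2\partial_u\int_0^t\rho(s)\,ds$.
\end{definition}

This solution exists and is unique. It is given by $\rho=\partial_uH$, where
\begin{equation}\label{eq:HL}
H(t,u)=\mc H_tH_0(u):=\sup_{y\in\RR}\Big\{H_0(y)-\frac{(u-y)^2}{4t}\Big\},
\qquad H_0(y)=\int_0^y\rho_0
\end{equation}
is the Hopf--Lax formula; see \cite[Chapter 3]{E}.

\begin{remark}
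Definition \ref{def:ent} agrees with the second law. The thermodynamic entropy of
the chain is an increasing function of $v+\log\rho$. A discontinuity with values
$\rho_-$ on the left and $\rho_+$ on the right moves to the left. By the
Rankine--Hugoniot relations, its passage changes $v+\log\rho$ by
\[
\log\frac{\rho_+}{\rho_-}-2\,\frac{\rho_+-\rho_-}{\rho_++\rho_-}.
\]
This is positive exactly when $\rho_+>\rho_-$, which is Kruzhkov's condition.
\end{remark}

\section{Statement of results}\label{sec:res}

Fix $T>0$ and put $t_n=Tn/\eps$. Fix integers $K=K_n$ with
$(\log n)^2\le K=n^{o(1)}$. We assume only that the initial configuration has no
very large value and no long vacuum:
\begin{equation}\label{eq:H}\tag{H}
\xi_x(0)\le K,\qquad \eta_x(0)\le K,\qquad
\sum_{y=x+1}^{x+K}\xi_y(0)\ge1\qquad\text{for all }x.
\end{equation}
Under a local Gibbs measure the $\xi_x$ are independent Gamma variables. If their
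shape and scale parameters stay in a compact subset of $(0,\infty)^2$, then
\eqref{eq:H} holds w.o.p.

\begin{theorem}[Hydrodynamic limit beyond shocks]\label{th:hl}
Let $1/5<\kappa<1$. Let $(e,v)$ be the entropy solution of \eqref{eq:euler} with
initial value $(e_0,v_0)\in L^\infty(\TT)^2$. For $G\in C^\infty(\TT)$ put
\[
\mc E_n(t,G)=\Big|\frac1n\sum_{x\in\TT_n}G\big(\tfrac xn\big)
\begin{pmatrix}V(\eta_x(tn/\eps))\\ \eta_x(tn/\eps)\end{pmatrix}
-\begin{pmatrix}\langle e(t),G\rangle\\ \langle v(t),G\rangle\end{pmatrix}\Big|.
\]
Assume that \eqref{eq:H} holds with probability tending to one, and that
$\mc E_n(0,G)\to0$ in probability for every $G$. Then
$\sup_{t\le T}\mc E_n(t,G)\to0$ in probability for every $G$.
\end{theorem}

This is a consequence of a pathwise statement.

\begin{theorem}\label{th:path}
Let $1/5<\kappa<1$. Uniformly over initial configurations satisfying
\eqref{eq:H}, the following hold w.o.p. for all $t\le t_n$ and all $x$.
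\begin{enumerate}[\rm i)]
\item $V(\eta_x(t))\le K^C$.
\item $\big|h_x(t)-\eps^{-1}\log(P_te^{\eps h(0)})_x\big|
\le K^C(1+t^{1/4}+\eps^3t)$. Consequently
\begin{equation}\label{eq:rate}
\sup_{0<s\le T}\big\|H^n(s,\cdot)-\mc H_sH^n(0,\cdot)\big\|_\infty
\le K^C\big(n^{\kappa-1}+n^{-2\kappa}\big).
\end{equation}
\item If $\kappa>1/3$ and $t\ge\eps^{-2}$, then
$\nu_{t,x}(\xi)=\eps^{-1}\nabla\log(P_te^{\eps h(0)})_x+\oo$.
\end{enumerate}
\end{theorem}

The main term in iii) solves a discrete viscous Burgers equation, whose shock
layers have width $\eps^{-1}\gg\ell$. So iii) describes the density inside the
shocks as well.

The bound \eqref{eq:rate} also gives the fluctuations. They have the form found
by Rezakhanlou \cite{R02} for the exclusion process.

\begin{theorem}[Fluctuations beyond shocks]\label{th:clt}
Let $1/4<\kappa<1/2$, and let $H_0,H$ be as in \eqref{eq:HL}. Assume that
\eqref{eq:H} holds with probability tending to one, and that
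$\sqrt n(H^n(0,\cdot)-H_0)$ converges in law, locally uniformly, to a continuous
process $\mc W$. Let $\mc M(t,u)$ be the set of maximizers in \eqref{eq:HL}.
Then, in the sense of finite dimensional distributions in
$(t,u)\in(0,T]\times\RR$,
\[
\sqrt n\big(H^n(t,u)-H(t,u)\big)\Longrightarrow\max_{y\in\mc M(t,u)}\mc W(y).
\]
\end{theorem}

For a local Gibbs measure with Lipschitz profiles, $\mc W$ is Gaussian. The limit
is then Gaussian away from the shocks, and it is a maximum of Gaussian variables
on them.

\begin{remark}
We do not treat $\kappa\le1/5$, which includes the strongly asymmetric case
$\kappa=0$, and we do not prove local equilibrium. The condition $\kappa>1/5$
means that $t_n\ll\eps^{-6}$, and it is used only in \eqref{eq:fifth}. For any
$\kappa\in(0,1)$, our proof gives Theorem \ref{th:hl} under the additional
assumption that $\max_xV(\eta_x(t))$ stays of order $n^{o(1)}$. Heuristically,
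mode coupling \cite{SS} gives the heat mode with wave number $k$ an anomalous
relaxation rate $\eps k^{5/3}$. This overtakes the diffusive rate $k^2$ precisely
at times of order $\eps^{-6}$.
\end{remark}

\section{Sketch of the proof of the main theorems}\label{sec:sketch}

\subsection{The bootstrap}
Fix an initial configuration satisfying \eqref{eq:H}, and set
\[
L=K^7,\qquad B=L^{300},\qquad \tau=\eps^{-4}B^{-20},\qquad
t_0=(\eps K^3)^{-2},\qquad Z_x=e^{\eps h_x}.
\]
Since $B=n^{o(1)}$, we have $B^C\oo=\oo$. We work up to the stopping time
\[
\sigma=t_n\wedge\inf\{t:\max_x\xi_x(t)\ge B\}.
\]

\begin{proposition}\label{pr:CH}
W.o.p., for all $0\le s\le t\le\sigma$ and all $x$,
\[
\big|\eps h_x(t)-\log(P_{t-s}Z(s))_x\big|\le\eps B^3(1+t-s)^{1/4}+(t-s)/\tau .
\]
\end{proposition}

\begin{proposition}\label{pr:vol}
Let $\kappa>1/5$. W.o.p., $\eta_x(t)\le B^9$ and $\nu_{t,x}(\eta)\le L$ for all
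$t\le\sigma$ and all $x$.
\end{proposition}

\begin{proposition}\label{pr:en}
Let $\kappa>1/5$. W.o.p., $\xi_x(t)\le3L^{270}$ for all $t\le\sigma$ and all $x$.
\end{proposition}

The function $t\mapsto\max_x\xi_x(t)$ is continuous. Hence Proposition
\ref{pr:en} shows that $\sigma=t_n$ w.o.p.

\subsection{Tools}
If $M$ is a martingale with $M_0=0$ and jumps bounded by $a$, then
\cite[Lemma 2.1]{vdG}
\[
\mathbb P\big(|M_t|\ge y\text{ and }\langle M\rangle_t\le s^2
\text{ for some }t\big)\le2\exp\Big(-\frac{y^2}{2(s^2+ay)}\Big).
\]
Thus, w.o.p.,
\begin{equation}\label{eq:mart}
|M_t|\le K(s+a)\quad\text{whenever}\quad\langle M\rangle_t\le s^2 .
\end{equation}
We apply this to martingales stopped at $\sigma$, for fixed sites and integer
times, and take a union bound. To pass to real times, note that w.o.p. each clock
rings at most $K$ times, and each value is moved at most $K$ times, in any unit
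time interval. During such an interval $\eps h_x$ changes by $O(\eps KB)$, and
$\nu_{t,x}(\varphi)$ changes by $\oo$ for the functions $\varphi$ used below.
These changes are smaller than all our error terms, and we will not mention them
again.

We use the standard bounds
\begin{equation}\label{eq:hk}
\sum_y|\nabla^kp_t(y)|\,e^{|y|/\sqrt{1+t}}\le C(1+t)^{-k/2},\qquad 0\le k\le3,
\end{equation}
and the following lemma.

\begin{lemma}\label{le:conv}
\begin{enumerate}[\rm i)]
\item For $t\ge2$ we have $\Delta\log p_t\ge-2/t$. A constant lower bound on
$\Delta\log$ is preserved by sums of positive functions. In particular
$\Delta\log P_tF\ge-2/t$ for $F>0$.
\item If $\Delta f,\Delta\hat f\ge-2/\theta$ and $|f-\hat f|\le E$, then for
every integer $\lambda\ge1$,
\[
\nabla\hat f_{y-\lambda}-\frac{2E}\lambda-\frac{4\lambda}\theta
\le\nabla f_y\le
\nabla\hat f_{y+\lambda}+\frac{2E}\lambda+\frac{4\lambda}\theta .
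\]
\end{enumerate}
\end{lemma}

\begin{proof}
The kernel $p_t$ is the law of a difference of independent Poisson variables, so
it is log-concave. It satisfies $p_t(j-1)-p_t(j+1)=(j/t)p_t(j)$. Put
$r_j=p_t(j+1)/p_t(j)$. Subtracting two consecutive relations gives
\[
(1/r_j-1/r_{j-1})+(r_j-r_{j+1})=1/t .
\]
Both brackets are nonnegative. Hence $r_j/r_{j-1}\ge1-r_j/t\ge1-1/t$ for
$j\ge0$, and the first claim follows by symmetry. The claim about sums is the
Cauchy--Schwarz inequality.

For the upper bound in ii), use
\[
\nabla f_y\le\frac{f_{y+\lambda}-f_y}\lambda+\frac{2\lambda}\theta,\qquad
\frac{\hat f_{y+\lambda}-\hat f_y}\lambda
\le\nabla\hat f_{y+\lambda}+\frac{2\lambda}\theta .
\]
The lower bound is symmetric.
\end{proof}

\subsection{Conclusion of the proofs}

\begin{proof}[Proof of Theorem \ref{th:path}]
Item i) and the first bound in ii) follow from the three propositions. For
\eqref{eq:rate} we claim that
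\begin{equation}\label{eq:lap}
\log(P_tZ(0))_x=\sup_j\Big\{\eps h_{x+j}(0)-\frac{j^2}{4t}\Big\}
+O\big(K^4(1+\eps^4t)\big).
\end{equation}
Recall that $h(0)$ is $K$-Lipschitz. If $t\le\eps^{-2}$, both the logarithm and
the supremum equal $\eps h_x(0)+O(K^2)$. Otherwise we use the local expansion
\[
\log p_t(j)=-j^2/4t+O(\log n+j^4/t^3)\qquad\text{for }|j|\le10\eps Kt,
\]
and the Chernoff bound $p_t(j)\le e^{-2\eps K|j|}$ for the remaining $j$. This
proves \eqref{eq:lap}. Since $t^{1/4}\le\eps^{-1}+\eps^3t$, we obtain
\eqref{eq:rate}.

If $\kappa>1/3$ then $\eps^4t_n=\oo$, so $\log P_tZ(0)=\eps h(t)+\oo$. By
\eqref{eq:f} and \eqref{eq:rho} below, $\nu_{t,x}(\xi)=\eps^{-1}\nabla f_x+\oo$
for a function $f$ with $f=\eps h(t)+\oo$ and $|\Delta f|\le C\eps^2K^6$. Item
iii) follows by applying Lemma \ref{le:conv} to $\log P_tZ(0)$ and $f$, with
$\lambda=\eps^{-1}n^{-c}$ and $c$ small.
\end{proof}

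\begin{proof}[Proof of Theorem \ref{th:hl}]
The functions $H^n(0,\cdot)$ are increasing and have periodic increments. The
assumption therefore gives $|H^n(0,y)-H_0(y)|\le o(1)(1+|y|)$ in probability. By
\eqref{eq:rate}, $H^n\to H$ uniformly on $[0,T]\times[0,1]$. Summing by parts,
the empirical measure of $\xi$ converges to $\rho(t,u)\,du$, uniformly in
$t\le T$.

By \eqref{eq:ode} and Dynkin's formula, the increment of
$n^{-1}\sum_xG(x/n)\eta_x$ up to time $tn/\eps$ equals
\[
\int_0^t\frac2n\sum_xG'\big(\tfrac xn\big)\,\xi_x(sn/\eps)\,ds
+O\big(K^C/(n\eps)\big)+M_t,
\]
with $\langle M\rangle_T\le K^C/(n^2\eps)$ on the event in Theorem \ref{th:path}
i). This gives the convergence of the volume. The convergence of the energy
follows from $V(\eta_x)=\xi_x-1+\eta_x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:clt}]
The error in \eqref{eq:rate} is $o(n^{-1/2})$. Write
$H^n(0,\cdot)=H_0+n^{-1/2}\mc W_n$. By Skorokhod's representation we may assume
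that $\mc W_n\to\mc W$ locally uniformly. Since $\mc W_n$ has periodic
increments, it grows at most linearly, uniformly in $n$. So maximizers $y_n$ in
$\mc H_tH^n(0,\cdot)(u)$ stay bounded and accumulate only on $\mc M(t,u)$. It
remains to note that
\[
\max_{\mc M(t,u)}\mc W_n\le
\sqrt n\big(\mc H_tH^n(0,\cdot)(u)-H(t,u)\big)\le\mc W_n(y_n).\qedhere
\]
\end{proof}

\section{The microscopic Cole--Hopf transform}\label{sec:CH}

\subsection{Proof of Proposition \ref{pr:CH}}
The definition of $h$ gives the exact identity
\[
(\mc L-\Delta)Z_x=Z_x\big[\eps^2\xi_x\xi_{x+1}
-(e^{\eps\xi_{x+1}}-1)(1-e^{-\eps\xi_x})\big].
\]
The terms of order $\eps^2$ cancel. With $a_x=\xi_x^2\xi_{x+1}$ and
$b_x=\xi_x\xi_{x+1}^2$ we get, up to time $\sigma$,
\[
(\mc L-\Delta)Z_x=\tfrac12\eps^3Z_x(a_x-b_x)+O(\eps^4B^4Z_x).
\]
The cubic term is removed by a local corrector. Let $Q_x=\xi_x^2Z_x$. An exchange
on $(x,x+1)$ turns $Q_x$ into $Q_{x+1}e^{-\eps\xi_x}$, and an exchange on
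$(x-1,x)$ turns it into $Q_{x-1}e^{\eps\xi_x}$. Together with \eqref{eq:ode} this
gives
\begin{align*}
(\mc L-\Delta)Q_x&=\eps Z_x(-b_x+a_{x-1}+2a_x-2b_{x-1})+O(\eps^2B^4Z_x)\\
&=\eps Z_x\big(3(a_x-b_x)-\nabla(a-2b)_x\big)+O(\eps^2B^4Z_x).
\end{align*}
Therefore $W_x=Z_x-\eps^2Q_x/6$ satisfies
\begin{equation}\label{eq:W}
(\mc L-\Delta)W_x=\nabla\Gamma_x+O(\eps^4B^4Z_x),\qquad
\Gamma_x=\tfrac16\eps^3Z_x(a_x-2b_x).
\end{equation}

First let $t-s\le\tau$. Put $\bar Z(r)=P_{r-s}Z(s)$. This function is increasing
in space, and $\nabla\bar Z\le\eps B\bar Z$. We stop the process also at the
first time $r\ge s$ at which $Z_y(r)\ge2\bar Z_y(r)$ for some $y$. We apply
Dynkin's formula to $(P_{t-r}W(r))_x/\bar Z_x(t)$ for $r\in[s,t]$.

\smallskip\noindent\emph{Drift.}
The kernel $p$ is unimodal. Also $\bar Z_x(r)\le2\bar Z_x(t)$, because $\bar Z$
is increasing in space. A summation by parts then gives
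\[
\sum_y|\nabla p_{t-r}(x-y)|\,\bar Z_y(r)
\le C\big(\eps B+(1+t-r)^{-1/2}\big)\bar Z_x(t).
\]
By \eqref{eq:W}, the drift contributes
$O\big(\eps^4B^4(t-s)+\eps^3B^3\sqrt{t-s}\big)$.

\smallskip\noindent\emph{Martingale.}
Define a probability measure on $\TT_n$ by
\[
\pi_r(y)=\frac1{\bar Z_x(t)}\sum_{z\in y+n\ZZ}p_{t-r}(x-z)\bar Z_z(r).
\]
An exchange on $(y,y+1)$ produces a jump of size at most
$C\eps B(\pi_r(y)+\pi_r(y+1))$. Let $m=\min(t-r,r-s)$, and note that
$m\le Cn^2$. If $m\ge2$, Lemma \ref{le:conv} gives $\Delta\log\pi_r\ge-4/m$. So
$\pi_r\ge c\max\pi_r$ within distance $\sqrt m$ of a maximum point, and hence
$\max\pi_r\le C(1+m)^{-1/2}$. The quadratic variation is therefore at most
$C\eps^2B^2\sqrt{1+t-s}$. By \eqref{eq:mart} the martingale is
$O(\eps KB(1+t-s)^{1/4})$.

\smallskip
Now $W=Z(1+O(\eps^2B^2))$ and $\eps(1+t-s)^{1/4}\le2B^{-5}$. We conclude that
\[
\big|\log Z_x(t)-\log\bar Z_x(t)\big|\le\eps B^3(1+t-s)^{1/4}\le2B^{-2}.
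\]
In particular, the additional stopping does not occur. For $t-s>\tau$ we iterate
this bound over consecutive intervals of length $\tau$, using that $P$ is linear
and order preserving.\qed

\subsection{Smooth approximations of the height}
Let $h'_x=K^{-1}\sum_{j=0}^{K-1}h_{x+j}(0)$. By \eqref{eq:H},
$\nabla h'\in[1/K,K]$ and $|h'-h(0)|\le K^2$. Define
\[
f^0(t)=\log P_te^{\eps h'},\qquad f^s(t)=\log P_{t-s}Z(s)\quad(0<s\le\sigma).
\]
Then $\nabla f^0\in[\eps/K,\eps K]$. Each $f=f^s$ solves
\begin{equation}\label{eq:HJ}
\partial_tf_y=e^{\nabla f_{y+1}}+e^{-\nabla f_y}-2 .
\end{equation}
From now on we work on the event of Proposition \ref{pr:CH}. For
$s\le t\le\sigma$ it gives
\begin{equation}\label{eq:fs}
|\eps h(t)-f^s(t)|\le2\eps B^3(1+t-s)^{1/4}+(t-s)/\tau .
\end{equation}

Let $\tau_j=2^j\tau$. Let $s_j(t)$ be the largest multiple of $\tau_j$ not
exceeding $(t-\tau_j)_+$, and put $F_j(t)=f^{s_j(t)}(t)$. For $t\le\sigma$,
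\begin{equation}\label{eq:Fj}
|F_j-\eps h|\le C2^j,\qquad\text{and}\qquad
\Delta F_j\ge-2/\tau_j\ \text{ if }t\ge\tau_j .
\end{equation}
Let $\tau_J\le t\le\sigma$ and $\tau^{-1/2}\le a\le1$. For each $j<J$, apply
Lemma \ref{le:conv} ii) to $F_j$ and $F_{j+1}$ with the length
$\lceil2^j/a\rceil$. Each step has error $O(a)$, and $J\le K$. Hence there is an
integer $0\le\lambda\le2^{J+1}/a$ such that, for all $y$,
\begin{equation}\label{eq:tele}
(\nabla F_J)_{y-\lambda}-CKa\le(\nabla F_0)_y\le(\nabla F_J)_{y+\lambda}+CKa .
\end{equation}

\begin{lemma}\label{le:slope}
Let $s\le t\le\sigma$.
\begin{enumerate}[\rm i)]
\item For $y\ge x$,
\[
\eps(y-x)/2K-C\le\eps h_y(t)-\eps h_x(t)\le2\eps K(y-x)+C .
\]
\item If $s=0$ or $t-s\ge\eps^{-3}/2$, then $\eps/3K\le\nabla f^s(t)\le3\eps K$.
\item If $s=0$ and $t\ge t_0$, or if $t-s\ge\eps^{-3}$, then
$|\nabla^kf^s(t)|\le C(\eps K^3)^k$ for $k=1,2,3$. Consequently
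$|\partial_tf^s|\le C\eps^2K^6$ and $|\partial_t\nabla f^s|\le C\eps^3K^9$.
\end{enumerate}
\end{lemma}

\begin{proof}
If $t<2\tau$, then $F_0=f^0$. Otherwise choose $J$ with $\tau_J\le t<2\tau_J$, so
that $F_J=f^0$, and take $a=\tau^{-1/2}=\eps^2B^{10}$ in \eqref{eq:tele}. In both
cases $\nabla F_0\in[\eps/2K,2\eps K]$, and i) follows from \eqref{eq:Fj}.

Item ii) is already known for $s=0$. For $s>0$, the semigroup preserves the
inequalities in i), so $f^s(t)$ satisfies them. Also
$\Delta f^s(t)\ge-4\eps^3$. Comparing $\nabla f^s$ with difference quotients over
the length $\eps^{-3/2}$ gives ii).

For iii), write $e^{f^s(t)}=P_{t_0}e^{f^s(t-t_0)}$. By ii) and \eqref{eq:hk},
\[
|\nabla^ke^{f^s(t)}|\le Ct_0^{-k/2}e^{f^s(t-t_0)}\le Ct_0^{-k/2}e^{f^s(t)}.
\]
This gives the bounds on the space derivatives. The bounds on the time
derivatives follow from \eqref{eq:HJ}.
\end{proof}

\section{The bound on the volume}\label{sec:vol}

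\subsection{A tagged oscillator}
Label the values of $\eta$ at time $0$, and let the labels follow the exchanges.
The position $X$ of a given label is a simple random walk. By \eqref{eq:mart},
$|X_t-X_s|\le CK\sqrt{1+t-s}$ w.o.p. Write $\xi^\pm=\xi_{X\pm1}$ and
\[
\zeta=\eta_X+\tfrac\eps2(h_X+h_{X-1}).
\]
When $X$ jumps by $\pm1$, the quantity $\zeta$ jumps by $\pm\eps\xi^\pm$. The
other exchanges leave it unchanged. The mean of these jumps cancels the drift of
$\eta_X$ in \eqref{eq:ode} exactly. Thus
\begin{equation}\label{eq:zeta}
d\zeta=\tfrac{\eps^2}2\,\xi_X(\xi^++\xi^-)\,dt+dN,\qquad
d\langle N\rangle=\eps^2\big((\xi^+)^2+(\xi^-)^2\big)dt,
\end{equation}
where $N$ is a martingale with jumps bounded by $\eps B$.

We now prove that $\eta_X\le B^9$. Consider a subinterval of $[0,\sigma]$ of
length $r\le\theta:=\eps^{-2}B^6$. The increment of $N$ is $O(KB^4)$, and the
drift of $\zeta$ is at most $B^8$. For $\lambda\ge0$ we have
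$\sum_{j\ge0}p_r(j)e^{\lambda j}\ge\frac12e^{\lambda^2r}$. So Proposition
\ref{pr:CH} and Lemma \ref{le:slope} i) show that $\eps h_X$ increases by at
least $\eps^2r/4K^2-CK^2B^3$. Hence $\eta_X$ increases by at most $2B^8$.

If moreover $r=\theta$ and $\eta_X\ge2\log B$ on the whole interval, then the
drift of $\zeta$ is at most $B^5$, and the increment of $\eta_X$ is negative. By
induction, $\eta_X\le3B^8$ at the multiples of $\theta$. Therefore
$\eta_X\le B^9$ up to time $\sigma$.

\subsection{Reduction to a deterministic estimate}
It remains to prove that $\nu_{t,x}(\eta)\le L$. For the bootstrap it is
essential that this bound involves no power of $B$.

Let $\iota$ be the uniform probability on $\{0<|j|\le\ell\}$, and put
$\widetilde\Delta f_y=\nabla f_{y+1}-\nabla f_{y-1}$. By \eqref{eq:ode} and
Duhamel's formula,
\[
\nu_{t,\cdot}(\eta)=\iota*\Big(P_t\eta(0)
-\int_0^tP_{t-s}\widetilde\Delta(\eps h(s))\,ds\Big)+M .
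\]
The martingale term has jumps at most $CB^9/\ell$. Its quadratic variation is at
most
\[
CB^{18}\int_0^\infty\|\nabla P_r\iota\|_{\ell^2(\TT_n)}^2\,dr\le CB^{18}/\ell,
\]
so $M=\oo$. By \eqref{eq:Fj} and \eqref{eq:hk}, replacing $\eps h$ by $F_0$ costs
$O(\log n)$. It is thus enough to show that
\begin{equation}\label{eq:goal}
-\int_0^t\big(P_{t-s}\widetilde\Delta F_0(s)\big)_x\,ds\le CK^6 .
\end{equation}

Consider the maximal intervals of the form $I=[k\tau_J,(k+1)\tau_J)$ with
$J\ge0$, $k\ge1$ and $(k+2)\tau_J\le t$. They are disjoint. There is a bounded
number of each size, so there are $O(\log n)$ of them. Their union is an interval
$\mc I$, possibly empty. The rest of $[0,t]$ is covered by $[0,\tau]$ and an
interval of length $2\tau$. Since $\Delta F_0(s)\ge-C/(1+s\wedge\tau)$, this rest
contributes at most $C\log n$ to \eqref{eq:goal}. If $\kappa>1/3$, then
$\mc I$ is empty and the proof is complete.

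On $\mc I$ put $r=t-s$, $g=\nabla F_0(s)$ and $\bar g(s)=(P_rg)_x$. Then
$\bar g\in[\eps/3K,3\eps K]$. Away from the multiples of $\tau$,
\eqref{eq:HJ} and Lemma \ref{le:slope} give
\[
(\partial_s-\Delta)(F_0)_y=\tfrac12(g_y^2+g_{y+1}^2)+O(\eps^4K^8).
\]
On an interval $I$ of the partition let $R=\max_Ir$. Then $R/2\le r\le R$ and
$\tau_J\le R$. Put
\[
d=2K\sqrt R,\qquad \omega(s)=\osc_{|y-x|\le d}g_y .
\]
We write $g^2=\bar g^2+2\bar g(g-\bar g)+(g-\bar g)^2$ and apply $P_r\nabla$. By
\eqref{eq:hk},
\begin{equation}\label{eq:logc}
-\big(P_r\widetilde\Delta F_0\big)_x=-\frac d{ds}\log\bar g
+O\Big(\frac K{\eps\sqrt r}\big(\omega^2+\eps^4K^8\big)\Big).
\end{equation}
At a multiple of $\tau$, the function $F_0$ jumps by $O(1)$, so $\log\bar g$
jumps by $O(K/(\eps\sqrt r))$. The oscillation of $\log\bar g$ is $O(\log K)$.
Hence the integral over $\mc I$ of all the terms in \eqref{eq:logc} not involving
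$\omega$ is at most $CK(1+\sqrt t/(\eps\tau))$.

\subsection{The oscillation along a vertical line}
Fix $I$, of length $\tau_J$, and let $G=\nabla F_J$. We claim that for
$\lambda\ge\sqrt{\tau_J}$,
\begin{equation}\label{eq:osc}
\int_I\osc_{|y-x|\le\lambda}G_y(s)\,ds\le C\lambda\log K .
\end{equation}
On $I$ the function $F_J$ is a single solution of \eqref{eq:HJ}. So
\[
\partial_sG_y=\big(e^{G_{y+1}}-e^{G_y}\big)+\big(e^{-G_y}-e^{-G_{y-1}}\big),
\qquad \eps/3K\le G\le3\eps K .
\]
Let $\Psi_\pm$ be primitives of $e^{\pm u}/u$, and let $\Theta=\Psi_+-\Psi_-$. On
the range of $G$ we have $2\le\Theta'\le3$, and $\Psi_-$ has oscillation
$O(\log K)$. Since $1/u$ is decreasing, we have the entropy inequality
\begin{align*}
\partial_s\log G_y
&\ge\Psi_+(G_{y+1})-\Psi_+(G_y)+\Psi_-(G_{y-1})-\Psi_-(G_y)\\
&=\Delta\Psi_-(G)_y+\Theta(G_{y+1})-\Theta(G_y).
\end{align*}
Multiply by $\chi_y=\chi((y-x)/\lambda)$, where $\chi\ge0$ is smooth, has compact
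support and equals one on $[-2,2]$. Summing and integrating, we get
\[
\int_I\sum_y\chi_y\big(\Theta(G_{y+1})-\Theta(G_y)\big)\,ds
\le C(\lambda+\tau_J/\lambda)\log K .
\]
By \eqref{eq:Fj}, each increment of $\Theta(G)$ is at least $-6/\tau_J$. The same
bound therefore holds for the absolute values of the increments. This proves
\eqref{eq:osc}.

By \eqref{eq:tele}, for $\tau^{-1/2}\le a\le1$ and a constant $C_0$,
\[
\omega(s)\le\osc_{|y-x|\le d+2^{J+1}/a}G_y(s)+C_0Ka .
\]
Then \eqref{eq:osc} and Markov's inequality give
\[
\big|\{s\in I:\omega(s)>2C_0Ka\}\big|\le C\Big(\frac da+\frac{2^J}{a^2}\Big).
\]
Recall that $\omega\le3\eps K$. Summing over dyadic $a$ between $\tau^{-1/2}$ and
$C\eps$, we obtain
\[
\int_I\omega^2\,ds\le CK^2\big(\tau_J/\tau+\eps d+2^J\log n\big)
\le CK^3(\eps d+\tau_J/\tau).
\]
The contribution of $I$ to the $\omega$ term in \eqref{eq:logc} is therefore at
most $CK^5(1+\sqrt t/(\eps\tau))$. Finally, because $\kappa>1/5$,
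\begin{equation}\label{eq:fifth}
\frac{\sqrt{t_n}}{\eps\tau}\le CB^{20}\,n^{1/2}\eps^{5/2}\longrightarrow0 .
\end{equation}
This proves \eqref{eq:goal} and Proposition \ref{pr:vol}.\qed

\section{The bound on the energy}\label{sec:en}

In this section we write
\[
m_q=\nu_{t,x}(\xi^q),\qquad \rho=m_1,\qquad D=m_2-\rho^2 .
\]

\subsection{A kinetic equation}

\begin{lemma}\label{le:repl}
W.o.p., for every label, for $q=1,2$, and for every interval
$I\subset[0,\sigma]$ of length at least $\eps^{-1}$,
\[
\frac1{|I|}\int_I\big((\xi^+)^q+(\xi^-)^q-2m_q(r,X_r)\big)\,dr=\oo .
\]
\end{lemma}

\begin{proof}
We may assume that $|I|\le2\eps^{-1}$. The position of another label relative to
$X$ jumps by $\pm1$ at rate $2$. The exception is that the jumps from $\pm1$ to
$0$ are replaced by jumps to $\mp1$, at rate $1$. It follows that
\[
\Xi=\sum_{j=1}^\ell\frac{(\ell-j)(\ell-j+1)}{4\ell}
\big(\xi_{X+j}^q+\xi_{X-j}^q\big)
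\]
satisfies $\mc S\Xi=2m_q-(\xi^+)^q-(\xi^-)^q$. Moreover $|\Xi|\le C\ell^2B^2$ and
$|\mc A\Xi|\le C\ell^2B^3$. The martingale part of $\Xi$ has jumps at most
$C\ell B^2$ and quadratic variation at most $C\ell^2B^4|I|$. By Dynkin's formula
and \eqref{eq:mart}, the average in the statement is
$O(B^3\eps\ell^2+KB^2\ell\sqrt\eps)=\oo$.
\end{proof}

We call $\varphi$ a \emph{test function} if it and its first three derivatives
are bounded by $B^C$ on $[-1-\log B,\infty)$. We divide $[2t_0,\sigma]$ into
consecutive \emph{windows} of length $\eps^{-2}$, the last one possibly shorter.

\begin{proposition}\label{pr:kin}
There is a field $w(t,x)$ such that, for any given test function $\varphi$, the
following holds w.o.p. On $[2t_0,\sigma]$ we have $|w|\le L$ and
$1/L\le\rho\le L$. For $t$ in a window starting at $t_1$,
\begin{equation}\label{eq:kin}
\nu_{t,\cdot}(\varphi)=P_{t-t_1}\nu_{t_1,\cdot}(\varphi)
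+\eps^2\int_{t_1}^tP_{t-r}\mc R_{r,\cdot}(\varphi)\,dr+\oo,
\end{equation}
where
\[
\mc R(\varphi)=D\,\nu(\varphi'')+\rho\,\nu(\xi\varphi')+w\,\nu(\varphi').
\]
\end{proposition}

\begin{proof}
Let $\theta=\eps^{-7/4}$, and let $f=f^s$ with $s=(t_1-2\eps^{-3})_+$. From time
$t_1-\theta$ to the end of the window, \eqref{eq:fs} and Lemma \ref{le:slope}
give
\begin{equation}\label{eq:f}
|\eps h-f|\le B^4\eps^{1/4},\qquad |\nabla^kf|\le C(\eps K^3)^k\quad(k=1,2,3).
\end{equation}
Put $\tilde\rho=\eps^{-1}\nabla f$ and $w=-\eps^{-2}(\partial_t+\Delta)f$. Then
$\tilde\rho\in[1/3K,3K]$, $|w|\le CK^6\le L$ and $|\nabla w|\le C\eps K^9$.

For each label let $\tilde\eta=\zeta-f_X$. Then $\tilde\eta=\eta_X+\oo$. When $X$
jumps by $\pm1$, the quantity $\tilde\eta$ jumps by
$\pm\eps(\xi^\pm-\tilde\rho)+O(\eps^2K^6)$. By \eqref{eq:zeta}, its drift is
$\eps^2\big(\frac12\xi_X(\xi^++\xi^-)+w\big)$.

\smallskip\noindent\emph{Step 1: Dynkin's formula.}
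Let $q_r(y)=(P_{t-r}\iota)(x-y)$, periodized on $\TT_n$. Let
\[
U(r)=\sum q_r(X)\varphi(\tilde\eta),
\]
where the sum is over the $n$ labels. Then
$U(r)=(P_{t-r}\nu_{r,\cdot}(\varphi))_x+\oo$. An exchange on $(y,y+1)$ changes
$U$ by at most
\[
B^C\big(|\nabla q_r(y+1)|+\eps q_r(y)+\eps q_r(y+1)\big).
\]
So the martingale part of $U$ has quadratic variation at most
$B^C(\ell^{-1}+\eps)$, and it is $\oo$.

Since $(\partial_r+\Delta)q=0$, a Taylor expansion gives, for
$t'\in[t_1-\theta,t]$,
\begin{multline}\label{eq:U}
U(t)-U(t')=\oo+\int_{t'}^t\sum\Big\{
\eps^2q\,\varphi'\Big(\frac{\xi_X(\xi^++\xi^-)}2+w\Big)\\
+\eps^2q\,\varphi''\,\frac{(\xi^+-\tilde\rho)^2+(\xi^--\tilde\rho)^2}2
+\eps\,\nabla q\,\varphi'\,(\xi^++\xi^--2\tilde\rho)\Big\}\,dr .
\end{multline}
Here $q,\nabla q,w,\tilde\rho$ are evaluated at $(r,X)$, and $\varphi',\varphi''$
at $\tilde\eta$. The Taylor remainder is bounded by
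\[
B^C\int_{t'}^t\big(\eps^3+\eps^2\|\nabla q_r\|_1+\eps\|\Delta q_r\|_1\big)dr=\oo .
\]

\smallskip\noindent\emph{Step 2: regularity in space.}
The part of the integral in \eqref{eq:U} with $r\ge t-2\theta$ is
$O(B^C\eps\sqrt\theta)=\oo$. Hence
$\nu_{t,\cdot}(\varphi)=P_\theta\nu_{t-\theta,\cdot}(\varphi)+\oo$. This has two
consequences. First, $\nu_{t,x}(\varphi)$ varies by $\oo$ over distances
$\ell$. Second, take $\varphi=\xi$ and use $\xi=\nabla h$. By \eqref{eq:f},
replacing $h$ by $f/\eps$ under $P_\theta\nabla$ costs
$CB^4\eps^{-3/4}\theta^{-1/2}=\oo$. Since $\tilde\rho$ varies by $\oo$ over times
$\theta$ and distances $K\sqrt\theta$, we get
\begin{equation}\label{eq:rho}
\rho(t,x)=\tilde\rho(t,x)+\oo .
\end{equation}
In particular $1/L\le\rho\le L$.

\smallskip\noindent\emph{Step 3: replacement.}
By Step 2 we may assume that $t-t_1\ge2\theta$. Cut $[t_1,t-\theta]$ into
intervals with lengths between $\eps^{-1}$ and $2\eps^{-1}$. On such an interval
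each $X$ moves by $O(K\eps^{-1/2})$. The quantities $\tilde\eta$, $\xi_X$ and
$\tilde\rho(r,X)$ vary by $\oo$. If $r_0$ is the left endpoint of the interval,
then \eqref{eq:hk} gives, for $k=0,1$,
\[
\sum\big|\nabla^kq_r(X_r)-\nabla^kq_{r_0}(X_{r_0})\big|
\le CK(\eps\theta)^{-1/2}(t-r)^{-k/2}=\oo\,(t-r)^{-k/2}.
\]
We can therefore freeze the coefficients of $\xi^++\xi^-$ and of
$(\xi^+)^2+(\xi^-)^2$ in \eqref{eq:U} on each interval, and apply Lemma
\ref{le:repl}. This replaces these two sums by $2\rho$ and $2m_2$. The total
error is
\[
\oo\int_{t_1}^t\big(\eps^2+\eps(t-r)^{-1/2}\big)dr=\oo .
\]
By \eqref{eq:rho}, the last term of \eqref{eq:U} then contributes $\oo$, and the
coefficient of $\eps^2q\varphi''$ becomes $D+\oo$. Finally, $\rho$, $D$ and $w$
vary by $\oo$ over distances $\ell$. So they can be taken out of the convolution
with $\iota$, and we obtain \eqref{eq:kin}.
\end{proof}

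\subsection{Maximum principle}

\begin{lemma}\label{le:mp}
Let $(\varphi_y)_{y\in[0,Y]}$, with $Y\le B$, be a deterministic family such that
$\partial_y^k\varphi_y$ is a test function for $k\le3$, uniformly in $y$. Put
$u(t,x,y)=\nu_{t,x}(\varphi_y)$. W.o.p. the following implication holds.

Suppose that $u\le0$ at time $2t_0$. Suppose also that
$\mc R(\varphi_y)\le-1/B$ at every point where $0<u\le1$ and
\[
y\in\{0,Y\}\qquad\text{or}\qquad
\big(\,|\partial_yu|\le1/B\ \text{ and }\ \partial_y^2u\le1/B\,\big).
\]
Then $u\le n^{-c}$ on $[2t_0,\sigma]$.
\end{lemma}

\begin{proof}
On a window, let $\tilde u$ be the right side of \eqref{eq:kin} without the error
term. By a union bound over a grid of values of $y$, the function $\tilde u-u$
and its first two $y$-derivatives are bounded by some $\delta=n^{-c}$.

Let $\mathfrak m(t)=\max_{x,y}\tilde u$. If $\delta<\mathfrak m\le1/2$, the
hypothesis applies at every maximum point. Since
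$\partial_t\tilde u=\Delta\tilde u+\eps^2\mc R$, the Lipschitz function
$\mathfrak m$ then decreases at rate at least $\eps^2/B$.

Suppose that $u\le2\delta$ at the start of the window. Then
$\mathfrak m\le2\delta$ throughout it, and $\mathfrak m\le\delta$ after a time
$\eps^{-2}$, because $1/B\ge\delta$. Thus $u\le3\delta$ on the window, and
$u\le2\delta$ at the start of the next one. We conclude by induction.
\end{proof}

To start the argument, we show that w.o.p.
\begin{equation}\label{eq:init}
\max_x\xi_x(t)\le2K\qquad\text{for }t\le2t_0 .
\end{equation}
Stop the process when this maximum reaches $2K$. In \eqref{eq:zeta} the drift is
then $O(\eps^2K^2t_0)$, and the martingale is $O(\eps K^2\sqrt{t_0})=O(1/K)$. By
\eqref{eq:fs} and $|\nabla f^0|\le\eps K$, the variation of $\eps h_X$ is also
$O(1/K)$. So every $\eta_X$ varies by $o(1)$, which proves \eqref{eq:init}.

\begin{lemma}\label{le:m2}
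W.o.p., $m_2\le L^{267}$ on $[2t_0,\sigma]$.
\end{lemma}

\begin{proof}
We apply Lemma \ref{le:mp} three times. We use the bounds $|w|\le L$ and
$1/L\le\rho\le L$, together with $\nu(\eta)\le L$ from Proposition \ref{pr:vol}.

\smallskip\noindent\emph{Step 1: $m_{1/2}\ge L^{-8}$.}
Let $Y=4L$, $\mu=L^{-7}$, and
\[
\Phi(y)=\nu\big(1-\exp(-e^y\xi)\big),\qquad u=\mu y^2-\Phi(y).
\]
The function $\Phi$ is increasing. Since $1-e^{-\xi}\ge\xi/(1+\xi)$, the
Cauchy--Schwarz inequality gives $\rho^2\le\Phi(0)(\rho+m_2)$. If $u>0$, then
$\Phi(0)\le16L^{-5}$, and hence $D\ge L^3/20$. By \eqref{eq:init} this does not
happen at time $2t_0$.

Clearly $u\le0$ at $y=0$. Also $\nu(\eta_+)\le\nu(\eta)+\rho\le2L$, so
$\nu(\eta\le Y)\ge1/2$. Thus $\Phi(Y)\ge1/4$, and $u\le0$ at $y=Y$.

At the remaining points in Lemma \ref{le:mp} we have $0\le\Phi'\le3\mu Y$ and
$\Phi''\ge\mu$. A direct computation then gives
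\[
-\mc R(\varphi_y)=D\Phi''+\rho e^{-y}(\Phi''-\Phi')-w\Phi'
\ge\mu(D-6LY)\ge1/B .
\]
We conclude that $\Phi(1)\ge\mu/2$. The claim follows from $1-e^{-z}\le\sqrt z$.

\smallskip\noindent\emph{Step 2: $m_p\le L^{31}$ for $p=9/8$.}
From now on the test functions do not depend on $y$. We have
\[
\mc R(\xi^q)=q^2Dm_q-q\rho\,m_{q+1}-qw\,m_q .
\]
Take $u=m_p-L^{30}m_{1/2}$. By \eqref{eq:init} and Step 1, it is negative at time
$2t_0$. If $u>0$, then $m_2\ge m_p-1\ge L^{21}$.

Log-convexity of the moments gives $\rho\,m_{p+1}\ge m_2m_p$. So when $u>0$,
\[
\mc R(\xi^p)\le\big(p(p-1)m_2+pL\big)m_p\le\tfrac16m_2m_p .
\]
On the other hand, $m_{3/2}\le(\rho m_2)^{1/2}$ and Step 1 give
\[
\mc R(\xi^{1/2})\ge\big(\tfrac14m_2-L^2-L^{10}m_2^{1/2}\big)m_{1/2}
\ge\tfrac15m_2m_{1/2}.
\]
Hence for $0<u\le1$,
\[
\mc R\big(\xi^p-L^{30}\xi^{1/2}\big)
\le m_2\big(\tfrac16u-\tfrac1{30}L^{30}m_{1/2}\big)\le-1 .
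\]
It follows that $m_p\le1+L^{30}\rho^{1/2}\le L^{31}$.

\smallskip\noindent\emph{Step 3.}
Take $u=m_2-L^{266}$, which is negative at time $2t_0$. H\"older's inequality
gives $m_2\le m_p^{8/15}m_3^{7/15}$. By Step 2, $\rho\,m_3\ge L^{-37}m_2^{15/7}$.
If $u>0$, this is at least $Lm_2^2$, and then
\[
\mc R(\xi^2)\le4m_2^2+2Lm_2-2Lm_2^2\le-1 .
\]
The lemma follows.
\end{proof}

\subsection{Proof of Proposition \ref{pr:en}}
Divide $[2t_0,\sigma]$ into intervals of length $\eps^{-2}L^{-268}$, the last one
possibly shorter, and fix a label. By Lemmas \ref{le:repl} and \ref{le:m2},
$\langle N\rangle$ increases by at most $3/L$ on each interval. So $N$ varies by
$O(K/\sqrt L)=o(1)$. By \eqref{eq:f} and Lemma \ref{le:slope}, $\eps h_X$ also
varies by $o(1)$. For $s<t$ in the same interval, \eqref{eq:zeta} therefore gives
\[
\eta_{X_t}(t)-\eta_{X_s}(s)=\frac{\eps^2}2\int_s^t\xi_X(\xi^++\xi^-)\,dr+o(1).
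\]
In particular, $\xi_X$ grows at most by a factor $1+o(1)$ on an interval.

Suppose that $\xi_X\ge L^{270}$ on a whole interval of full length. By Lemma
\ref{le:repl} and $\rho\ge1/L$, the integral term over that interval is at least
$L/2$. So $\xi_X$ is smaller at the end of the interval than at its start.

By induction, starting from \eqref{eq:init}, we have $\xi_X\le2L^{270}$ at the
start of every interval. Hence $\xi_X\le3L^{270}$ up to time $\sigma$.\qed

\end{document}
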